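\documentclass{amsart}
\usepackage{amssymb}
\usepackage{a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand\Sel{\mathop{\rm Sel}\nolimits}
\newcommand\Br{\mathop{\rm Br}\nolimits}
\newcommand\Res{\mathop{\rm Res}\nolimits}
\newcommand\fake{{\rm fake}}
\renewcommand\H{{\rm H}}
\renewcommand\P{\mathbb{P}}
\newcommand\F{\mathbb{F}}
\newcommand\A{\mathbb{A}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\Gm{\mathbb{G}_{\rm m}}
\newcommand\OO{\mathcal{O}}
\newcommand\FF{\mathcal{F}}
\newcommand\TT{\mathcal{T}}
\newcommand\Ad{\mathbf{A}_k}
\newcommand\bt{\mathbf{t}}
\newcommand\fa{\mathfrak{a}}
\newcommand\fp{\mathfrak{p}}

\begin{document}

\title[Cyclic covers failing the Hasse principle]
{A positive proportion of Hasse principle failures among cyclic covers of~$\P^1$}
\author{Claude}
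\date{Autonomous unpublished manuscript}


\begin{abstract}
For a binary form~$f$ of degree~$n$ over a number field~$k$ and a divisor $m$
of~$n$, the equation $y^m=f(x,z)$ defines a cyclic cover of~$\P^1$. When $m=2$,
a positive proportion of these curves in each positive genus are known to violate
the Hasse principle; the proof counts integral orbits in a representation that
has no known counterpart for general~$m$. In this paper we prove the same
conclusion for all $m\geq 3$ and $n\geq 7$, provided that $k$ contains the $p$-th
roots of unity for some prime $p$ dividing~$m$. The proof uses Hilbert
reciprocity to show that, among finitely many well-chosen twists of a curve, only
a few can have a rational point.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a number field with ring of integers~$\OO$ and ring of adeles~$\Ad$.
Let $m \geq 2$ be an integer and $n>2$ a multiple of~$m$. A binary form
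$f \in \OO[x,z]$ of degree~$n$ with nonzero discriminant defines a smooth,
projective, geometrically integral curve
$$
C_f \colon \quad y^m = f(x,z)
$$
in the weighted projective plane in which $x,y,z$ have weights $1,n/m,1$. It has
genus $(m-1)(n-2)/2$, and geometrically it is a cyclic cover of~$\P^1$ of
degree~$m$. We have inclusions
$$
C_f(k) \subset C_f(\Ad)^{\Br} \subset C_f(\Ad),
$$
where the middle term is the Brauer--Manin set. The curve is {\em locally soluble}
if $C_f(\Ad)$ is nonempty, and it {\em violates the Hasse principle} if moreover
$C_f(k)$ is empty.

Now order the forms by their height $H(f)$, the largest absolute value of a
coefficient of~$f$ under an embedding of $k$ into~$\mathbb{C}$. The locally soluble
curves then have positive density. This was shown by Poonen and Stoll~\cite{PSt}
for $m=2$ and $k=\Q$, and by Beneish and Keyes~\cite{BK} in general. On the other
hand, heuristics like those of Poonen and Voloch~\cite{PV} for plane curves
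suggest that the curves with a rational point have density zero once the genus
is at least~$2$. One therefore expects a positive proportion of the curves~$C_f$
to violate the Hasse principle.

In \cite{Bh1}, Bhargava proves this for $m=2$ and $k=\Q$, and he shows that the
proportion of curves with a rational point tends to zero as $n$ grows. Bhargava,
Gross and Wang~\cite{BGW} rule out all points of odd degree for a positive
proportion of the locally soluble curves, and Bhargava, Shankar and
Wang~\cite{BSW} have recently extended both results to other global fields. When
$m$ is even, $C_f$ maps onto the curve $y^2=f(x,z)$, so that these theorems also
give information about~$C_f$. Their proofs parametrize two-coverings by pencils
of quadrics, which are then counted by the geometry of numbers. Similar methods
are available in genus one \cite{Bh2,BES}. For odd~$m$ and genus at least~$2$ no
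such count is known, and as far as we are aware the problem has been open for
every triple $(k,m,n)$ of this kind. Watson~\cite{Wa} finds violations of the
Hasse principle among the twists of a fixed curve, assuming the $abc$ conjecture,
and unconditionally for certain composite exponents; but the twists of a fixed
curve form a set of density zero.

Our goal is to solve the problem for $n \geq 7$ whenever $m$ has a factor in
common with the number of roots of unity in~$k$. This includes the curves
$y^p=f(x,z)$ over every field containing the $p$-th roots of unity, and all even
exponents over every number field.

\begin{thm}\label{mainthm}
Let $m \geq 3$, let $n\geq 7$ be a multiple of~$m$, and let $k$ be a number field
that contains a primitive $p$-th root of unity for some prime $p$ dividing~$m$.
Order the binary forms of degree~$n$ over~$\OO$ by height.
\begin{enumerate}
\item The forms $f$ with $C_f(\Ad)\neq\emptyset$ and $C_f(\Ad)^{\Br}=\emptyset$
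have positive lower density. In particular, a positive proportion of the curves
$C_f$ violate the Hasse principle.
\item For every $\varepsilon>0$ there is a set $\FF$ of forms, defined by finitely
many congruence conditions, with the following property. The forms $f\in\FF$ with
$C_f(\Ad)\neq\emptyset$ have lower density $\ell>0$, while the forms $f\in\FF$
with $C_f(\Ad)^{\Br}\neq\emptyset$ have upper density at most $\varepsilon\ell$.
\end{enumerate}
\end{thm}

The theorem does not cover odd exponents over~$\Q$; see Remark~\ref{limits}. In
genus at least~$2$, the bound on~$n$ excludes the four pairs $(m,n)=(3,6)$,
$(4,4)$, $(5,5)$ and~$(6,6)$.

The proof rests on the fact that all twists $C_{cf}$ of a curve share the \'etale
algebra $L=k[T]/f(T,1)$. A rational point on $C_{cf}$ gives an element $x-Tz$
of~$L^*$ whose norm is determined by~$c$ up to $p$-th powers. If many twists have
points, then multiplicative relations among the constants~$c$ produce many
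elements of~$L^*$ whose norm is a $p$-th power. The Hilbert symbols at each place
of~$k$ define a bilinear form on the space of relations, and these forms add up to
zero. By congruence conditions on~$f$ we arrange that certain places together
contribute a form of large rank, whereas all other places together contribute a
form of bounded rank. So only a few of the twists can have points. The constants
$c$ are taken from a finite set that is independent of~$f$, so that twisting
changes the height by a bounded factor. No information on the class group of~$L$
or on the size of any Selmer group is needed.

Several of the ingredients are known. The map $x-T$ for cyclic covers, and the
role of the kernel of the norm, are taken from Poonen and Schaefer~\cite{PSc}. The
fake Selmer set of a curve is studied by Bruin and Stoll~\cite{BS} for $m=2$ and
by Mourao~\cite{Mo} for odd prime exponents. That global classes are isotropic
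for a sum of local pairings is a basic tool in the study of Selmer ranks, for
instance in \cite{KMR,PR}. Akhtari and Bhargava~\cite{AB} obtain a positive
proportion of insoluble Thue equations by attaching to each form finitely many
others that cannot all be soluble. We follow the same plan, with
Theorem~\ref{fewtwists} below in the place of their Diophantine bound for the
number of solutions. That theorem, and the local construction behind it, are the
new elements here.

After fixing notation in Section~\ref{notation}, we set up the fake Selmer set and
the local pairings in Section~\ref{pairing}, where we also give criteria for the
pairings to vanish. In Section~\ref{local} we construct forms over a local field
for which the pairing does not vanish. The two are played off against each other
in Section~\ref{twists}. The final section contains a sieve and the proof of
Theorem~\ref{mainthm}.


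\section{Notation}\label{notation}

Throughout, $k$, $m$, $n$ and $p$ are as in Theorem~\ref{mainthm}. Set $d=[k:\Q]$
and $D=d(n+1)$. For a place $v$ of~$k$, let $k_v$ be the completion. If $v$ is
finite, then we also write $v$ for the normalized valuation, and we let $\OO_v$,
$\fp_v$, $\F_v$ and $q_v$ be the valuation ring, the prime ideal, the residue
field and its order. We fix an isomorphism $\mu_p \cong \F_p$ and use it to write
Hilbert symbols of order~$p$ additively, with values in~$\F_p$.

For a ring $R$, let $V(R)$ be the module of binary forms of degree~$n$ over~$R$.
The discriminant of a form $f$ is denoted by $\Delta(f)$; it is homogeneous of
degree $2n-2$ in the coefficients. We call $f$ {\em regular} if $\Delta(f)$ and
$f(1,0)$ are nonzero. For a regular form $f\in V(k)$ we set $L=k[T]/f(T,1)$, and
for a regular form $f \in V(k_v)$ we set $L_v=k_v[T]/f(T,1)$. These algebras do
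not change when $f$ is multiplied by a nonzero constant. We write
$L_v=\prod_{w}L_w$ as a product of fields and denote the norm from $L_v$ to~$k_v$
by~$N$. For $P=(x,z)\in k_v^2$ with $f(P)\neq0$ we put
$$
\alpha(P)=x-Tz\in L_v^*, \qquad\text{so that}\qquad N(\alpha(P))=f(P)/f(1,0).
$$
Scaling $P$ multiplies $\alpha(P)$ by an element of~$k_v^*$ and $f(P)$ by an
$m$-th power.

Let $Z(X)$ be the number of $f\in V(\OO)$ with $H(f)\leq X$. It is asymptotic to a
positive constant times~$X^D$. The upper and lower density of a set
$\FF\subset V(\OO)$ are the upper and lower limit of
$\#\{f\in\FF : H(f)\leq X\}/Z(X)$ as $X\to\infty$. The forms that are not regular
have density zero. If $\fa\subset\OO$ is a nonzero ideal of index $|\fa|$, then
each residue class of $V(\OO)$ modulo~$\fa$ contains
\begin{equation}\label{count}
(1+o(1))\,|\fa|^{-n-1} Z(X)
\end{equation}
forms of height at most~$X$, uniformly for $|\fa|\leq X^{1/2}$. To see this, split
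the class into classes modulo the integer~$|\fa|$ and count lattice points in a
dilated convex body.


\section{Pairing the values of $x-T$}\label{pairing}

For a regular form $f\in V(k)$, the {\em fake Selmer set} $\Sel_\fake(f)$ consists
of all $\delta\in L^*/{L^*}^pk^*$ with the following property: for every place~$v$
there is a $P\in k_v^2$ with $f(P)\in {k_v^*}^m$ such that $\delta$ and
$\alpha(P)$ have the same image in $L_v^*/{L_v^*}^pk_v^*$. The next proposition is
a standard consequence of descent theory. We include the argument because $m$ need
not be prime.

\begin{proposition}\label{brauer}
If $C_f(\Ad)^{\Br}$ is nonempty, then so is $\Sel_\fake(f)$.
\end{proposition}
\begin{proof}
Let $\TT$ be the torus $(\Res_{L/k}\Gm)/\Gm$ and set $M=\TT[p]$. For every field
$F \supset k$, Hilbert's Theorem~90 shows that $\TT(F)=(L\otimes_k F)^*/F^*$ and
that $\H^1(F,\TT)$ injects into $\Br(F)$. The Kummer sequence of~$\TT$ therefore
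gives an exact sequence
\begin{equation}\label{kummer}
1\to (L\otimes_k F)^*/{(L\otimes_k F)^*}^pF^* \to \H^1(F,M)\to\Br(F).
\end{equation}
Let $C'\subset C_f$ be the open subset given by $y\neq0$. Then $x-Tz$ defines a
morphism $C'\to\TT$, and by pulling back the $p$-th power map we obtain an
$M$-torsor over~$C'$. Geometrically, it is given by extracting $p$-th roots of the
functions $(x-\omega z)/(x-\omega'z)$, where $\omega$ and $\omega'$ are roots of
$f(x,1)$. The divisors of these functions on~$C_f$ are divisible by~$m$, so the
torsor extends to an $M$-torsor $Y\to C_f$.

Take $(P_v)_v\in C_f(\Ad)^{\Br}$. An adelic point that is orthogonal to the Brauer
group survives descent by every torsor under a finite commutative group scheme
(see \cite[Section~6.1]{Sk} or \cite[Section~7]{St}). This means that there is a
class $\xi\in\H^1(k,M)$ whose restriction to each $k_v$ is the class of the fiber
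of~$Y$ above~$P_v$. The class of the fiber is a locally constant function
of~$P_v$, so we may move each $P_v$ into $C'(k_v)$. The restriction of~$\xi$ is
then the image of $(x-Tz)(P_v)$ under the injection in~\eqref{kummer}. Hence the
image of $\xi$ in $\Br(k)$ is locally trivial everywhere, and so it is trivial. It
follows that $\xi$ comes from an element of $L^*/{L^*}^pk^*$, and this element
lies in $\Sel_\fake(f)$.
\end{proof}

For $\beta,\beta'\in L_v^*$ we set
$\langle\beta,\beta'\rangle_v=\sum_w(\beta,\beta')_w$, the sum of the Hilbert
symbols of the fields~$L_w$. This is a bilinear form on the $\F_p$-vector space
$L_v^*/{L_v^*}^p$. We will use the following facts from class field theory (see
\cite[Chapter~XIV]{Se}).
\begin{itemize}
\item[(H1)] If $f$ is defined over $k$ and $\beta,\beta'\in L^*$, then
$\sum_v\langle\beta,\beta'\rangle_v=0$.
\item[(H2)] For $c\in k_v^*$ and $\beta\in L_w^*$ we have
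$(c,\beta)_w=(c,N_{L_w/k_v}\beta)_v$.
\item[(H3)] Let $v\nmid p$ be finite. Then $(\beta,\beta')_w=0$ if the normalized
valuations of $\beta$ and $\beta'$ in~$L_w$ are divisible by~$p$. If
$u\in\OO_v^*$ is not a $p$-th power and $\pi$ is a uniformizer of~$k_v$, then
$(u,\pi)_v\neq0$ and $(u,c)_v=v(c)\,(u,\pi)_v$ for all $c\in k_v^*$.
\item[(H4)] The dimension of $L_v^*/{L_v^*}^p$ is at most $(d+2)n$. Indeed, each
factor $L_w$ contributes $2+[L_w:\Q_p]$ if $v\mid p$, and at most~$2$ otherwise.
\end{itemize}
Since $p$ divides $n$, we can define
$$
G_v=\ker\left(N\colon L_v^*/{L_v^*}^pk_v^*\to k_v^*/{k_v^*}^p\right).
$$
By (H2) and the skew-symmetry of the Hilbert symbol, $\langle\ ,\ \rangle_v$
induces a bilinear form on~$G_v$.

Let $(P_i)_{i}$ be a finite family in $k_v^2$ with $f(P_i)\neq0$ for all~$i$. By a
{\em relation} among the $P_i$ we mean a family $\nu=(\nu_i)_i$ in~$\F_p$ with
$$
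\sum_i\nu_i=0\qquad\text{and}\qquad \prod_if(P_i)^{\nu_i}=1\ \text{ in }
k_v^*/{k_v^*}^p.
$$
A relation $\nu$ determines the element $\alpha(\nu)=\prod_i\alpha(P_i)^{\nu_i}$
of~$G_v$.

\begin{proposition}\label{vanish}
Let $v\nmid p$ be finite, let $f\in V(\OO_v)$ be regular, and let $(P_i)_i$ be as
above. Assume that one of the following holds.
\begin{enumerate}
\item We have $v(\Delta(f))\leq1$, and $v(f(P_i))$ is divisible by $p$ for all~$i$.
\item The reduction of $f$ is the product of a linear form and an irreducible form
of degree $n-1$ over~$\F_v$.
\end{enumerate}
Then $\langle\alpha(\nu),\alpha(\nu')\rangle_v=0$ for all relations $\nu,\nu'$
among the~$P_i$.
\end{proposition}
\begin{proof}
After scaling, each $P_i$ is a primitive vector in $\OO_v^2$. In both cases $f$ is
primitive, so $f=\prod_wg_w$, where $g_w$ is a primitive irreducible form
over~$\OO_v$ that corresponds to the factor $L_w$ of~$L_v$. Lift $\nu$ to a family
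of integers with sum zero, and set $\beta=\prod_i\alpha(P_i)^{\nu_i} \in L_v^*$.
The norm of $\alpha(P_i)$ from $L_w$ to $k_v$ is $g_w(P_i)/g_w(1,0)$, so
$$
v(N_{L_w/k_v}\beta)=\sum_i\nu_i\,v(g_w(P_i)).
$$
We claim that this sum is zero if $\deg g_w>1$ and is divisible by~$p$ if
$\deg g_w=1$. The claim implies that all components of~$\beta$ have valuation
divisible by~$p$. As the same applies to~$\nu'$, the proposition then follows
from~(H3).

In the first case, consider an index $i$ with $v(f(P_i))>0$, so that
$v(f(P_i))\geq2$. Choose coordinates over~$\OO_v$ in which $P_i=(0,1)$, and write
$f=\sum_jf_jx^jz^{n-j}$ in these coordinates. The discriminant lies in the ideal
$(f_0,f_1^2)$, and we have $v(f_0)\geq2$, so $f_1$ is a unit. Hence $P_i$ reduces
to a simple root of the reduction of~$f$. There is then exactly one $w$ with
$v(g_w(P_i))>0$. By Hensel's lemma this $g_w$ is linear, and
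$v(g_w(P_i))=v(f(P_i))$ is divisible by~$p$. The claim follows.

In the second case, Hensel's lemma gives $f=g_1g_2$, where $g_1$ is linear and the
reduction of $g_2$ has no root in $\P^1(\F_v)$. Thus $v(g_2(P_i))=0$ for all~$i$,
and $\sum_i\nu_i\,v(g_1(P_i))=\sum_i\nu_i\,v(f(P_i))$ is divisible by~$p$ because
$\nu$ is a relation.
\end{proof}


\section{A local construction}\label{local}

We define integers $a$ and $b$ by
$$
(a,b)=\begin{cases}
(2,2)&\text{if $m=3$,}\\
(2,3)&\text{if $m=4$,}\\
(2,1)&\text{if $m\geq5$ and $p$ is odd,}\\
(3,1)&\text{if $m\geq5$ and $p=2$,}
\end{cases}
$$
and we set $e=a+b$. Note that $n\geq8$ if $m$ is even. In each of the four cases
one checks that
\begin{equation}\label{ab}
a\geq2,\qquad 0<b<n-2a,\qquad p\nmid b,\qquad p\ \Big|\ \frac{m}{\gcd(a,m)},
\end{equation}
and that $0$, $e$ and $e+1$ are distinct modulo~$m$.

In this section, $v$ is a finite place with $q_v\equiv1\pmod m$. Let $\pi$ be a
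uniformizer of~$k_v$ and let $u$ be a unit whose reduction generates~$\F_v^*$.
Then $\pi$ and $u$ form a basis of the free $\Z/m\Z$-module $k_v^*/{k_v^*}^m$. For
$t\in I=\{1,\dots,5\}$ we define $Q_t=(x_t,1)\in k_v^2$ and $\gamma_t\in k_v^*$ by
the following table.
\begin{equation}\label{gammas}
\begin{array}{c|ccccc}
t&1&2&3&4&5\\ \hline
x_t&1&u&\pi&u\pi&0\\
\gamma_t&1&u^{-a}&\pi^e&u^a\pi^e&\pi^{e+1}
\end{array}
\end{equation}
Since $m\nmid a$, the $\gamma_t$ are distinct modulo $m$-th powers. No three of
them have the same valuation modulo~$m$, so we can choose $\eta\in\{1,u,u^2\}$
such that $\eta\pi$ differs from each $\gamma_t$ modulo $m$-th powers. A form
$f\in V(\OO_v)$ is called {\em special}, with respect to these choices, if
\begin{equation}\label{special}
f\equiv\eta\pi\,x^n+x^{n-a}z^a+\pi^bx^az^{n-a}+\pi^{e+1}z^n\pmod{\pi^n}.
\end{equation}

For the rest of this section, let $f$ be regular and special. By~\eqref{ab}, the
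Newton polygon of $f(x,1)$ has the vertices $(0,e+1)$, $(a,b)$, $(n-a,0)$ and
$(n,1)$. Accordingly, we have $L_v=L_0\times L_1\times L_2$, where the factors are
\'etale algebras of degrees $a$, $n-2a$ and~$a$, in all components of which $T$
has valuation
$$
-\frac1a,\qquad\frac{b}{n-2a},\qquad\text{and}\qquad1+\frac1a,
$$
respectively, for the valuation that extends~$v$. These numbers lie in the open
intervals $(-1,0)$, $(0,1)$ and~$(1,2)$. We write $\beta\sim\beta'$ if every
component of $\beta/\beta'$ is a unit that reduces to~$1$. As $v\nmid m$, the
quotient is then an $m$-th power.

\begin{proposition}\label{rigid}
For each $t\in I$ we have $f(Q_t)\in\gamma_t{k_v^*}^m$. Conversely, if
$P\in k_v^2$ satisfies $f(P)\in\gamma_t{k_v^*}^m$, then $\alpha(P)$ and
$\alpha(Q_t)$ have the same image in $L_v^*/{L_v^*}^pk_v^*$.
\end{proposition}
\begin{proof}
Let $P=(x,1)$ with $x\in\OO_v$. Exactly one term of \eqref{special} has minimal
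valuation at~$P$, and this valuation is at most $e+1<n$. Likewise, $x$ and $T$
have different valuations in each component of~$L_v$. Comparing valuations, we
find
\begin{equation}\label{regions}
\begin{array}{lll}
f(P)\sim x^{n-a},\quad&\alpha(P)\sim(-T,x,x)&\text{if $v(x)=0$,}\\
f(P)\sim\pi^bx^a,&\alpha(P)\sim(-T,-T,x)&\text{if $v(x)=1$,}\\
f(P)\sim\pi^{e+1},&\alpha(P)\sim(-T,-T,-T)\quad&\text{if $v(x)\geq2$.}
\end{array}
\end{equation}
Since $m$ divides $n$, this proves the first statement.

Now suppose that $f(P)\in\gamma_t{k_v^*}^m$. For $v(z)>0$ we have
$f(1,z)\sim\eta\pi$, so by the choice of~$\eta$ we may scale $P$ to be $(x,1)$
with $x\in\OO_v$. In the three cases of~\eqref{regions} the valuation of $f(P)$
equals $0$, $e$ and $e+1$. These are distinct modulo~$m$, so $P$ and $Q_t$ belong
to the same case. In the third case we are done. In the other two, $x/x_t$ is a
unit whose $a$-th power is an $m$-th power. If we write $x/x_t\sim u^j$, then $m$
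divides~$aj$, and so $p$ divides~$j$ by~\eqref{ab}. Hence $x/x_t$ is a $p$-th
power, and by~\eqref{regions} so is $\alpha(P)/\alpha(Q_t)$.
\end{proof}

Consider the integer vectors
$$
\lambda=(-1,\,1,\,-1,\,1,\,0)\qquad\text{and}\qquad\mu=(1,\,0,\,-e-1,\,0,\,e).
$$
Both have sum zero, and by~\eqref{gammas} we have
\begin{equation}\label{monomial}
\prod_t\gamma_t^{\lambda_t}=\prod_t\gamma_t^{\mu_t}=1
\end{equation}
identically in $u$ and~$\pi$. Let $R\subset\F_p^I$ be the subspace spanned by the
reductions of $\lambda$ and~$\mu$. By Proposition~\ref{rigid}, it consists of
relations among $Q_1,\dots,Q_5$.

\begin{proposition}\label{nonzero}
The bilinear form $(\nu,\nu')\mapsto\langle\alpha(\nu),\alpha(\nu')\rangle_v$
on~$R$ is not zero.
\end{proposition}
\begin{proof}
From \eqref{regions} we get $\alpha(Q_2)/\alpha(Q_1)\sim(1,u,u)$ and
$\alpha(Q_4)/\alpha(Q_3)\sim(1,1,u)$, so $\alpha(\lambda)$ is represented by
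$(1,u,u^2)$. For $\beta=(\beta_0,\beta_1,\beta_2)\in L_v^*$, it follows from (H2)
and (H3) that
$$
\langle(1,u,u^2),\beta\rangle_v=\Phi(\beta)\,(u,\pi)_v,\qquad\text{where}\quad
\Phi(\beta)=v(N_{L_1/k_v}\beta_1)+2\,v(N_{L_2/k_v}\beta_2).
$$
The norms of $T$ from $L_1$ and $L_2$ have valuations $b$ and $a+1$.
Using~\eqref{regions} again, we obtain
$$
\Phi(\alpha(Q_1))=0,\qquad\Phi(\alpha(Q_3))=b+2a,\qquad\Phi(\alpha(Q_5))=b+2a+2.
$$
Therefore
$$
\langle\alpha(\lambda),\alpha(\mu)\rangle_v
=\bigl(-(e+1)(b+2a)+e(b+2a+2)\bigr)\,(u,\pi)_v=b\,(u,\pi)_v,
$$
which is nonzero because $p\nmid b$.
\end{proof}


\section{Comparing twists}\label{twists}

Let $S_0$ be a finite set of places of~$k$ that contains the infinite places and
the places dividing~$m$, and let $r$ be a positive integer. Choose a set
$S_1=\{v_1,\dots,v_r\}$ of $r$ places outside~$S_0$ with
$q_{v_s}\equiv1\pmod m$. By weak approximation, there are for each $s$ elements
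$\pi_s,u_s\in k^*$ that can serve as $\pi$ and~$u$ at the place~$v_s$, and that
are $m$-th powers in $k_v$ for all other $v\in S_0\cup S_1$. Let
$\gamma_{s,t}\in k^*$ be the corresponding elements in~\eqref{gammas}, and fix a
choice $\eta_s$ of~$\eta$. For $\bt=(t_1,\dots,t_r)\in I^r$ we set
$$
c_\bt=\prod_{s=1}^r\gamma_{s,t_s}^{-1}\in k^*.
$$
Then $c_\bt$ is an $m$-th power at each place of~$S_0$, and $c_\bt\gamma_{s,t_s}$
is an $m$-th power at~$v_s$. Let $S_2$ be the finite set of places outside
$S_0\cup S_1$ at which some $\pi_s$ or $u_s$ is not a unit, and put
$S=S_0\cup S_1\cup S_2$.

We say that a regular form $f\in V(\OO)$ is {\em adapted} if it is special at each
$v_s$ and satisfies condition~(2) of Proposition~\ref{vanish} at each place
of~$S_2$. For such a form we set
$$
B(f)=S_0\cup\{v\notin S : v(\Delta(f))\geq2\}.
$$
The point of the following theorem is that its bound depends on~$f$ only through
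the size of~$B(f)$.

\begin{thm}\label{fewtwists}
Let $f$ be adapted and set $\rho=(d+2)n\cdot\#B(f)$. Then the number of
$\bt\in I^r$ for which $\Sel_\fake(c_\bt f)$ is nonempty is at most
$$
5^r\cdot(4/5)^{(r-\rho)/8}.
$$
\end{thm}
\begin{proof}
Let $\Sigma\subset I^r$ be the set of these $\bt$; we may assume that it is
nonempty. For each $\bt\in\Sigma$, choose $\delta_\bt\in L^*$ representing an
element of $\Sel_\fake(c_\bt f)$. For each place~$v$, choose $P_{\bt,v}\in k_v^2$
with
$$
c_\bt f(P_{\bt,v})\in{k_v^*}^m\qquad\text{and}\qquad
\delta_\bt\in\alpha(P_{\bt,v})\,{L_v^*}^pk_v^*.
$$
Let $W\subset\F_p^I$ and $W_\Sigma\subset\F_p^\Sigma$ be the subspaces of vectors
with sum zero. We define a linear map
$$
\Pi=(\Pi_1,\dots,\Pi_r)\colon W_\Sigma\to W^r,\qquad
\Pi_s(\nu)_t=\sum_{\bt\in\Sigma,\ t_s=t}\nu_\bt .
$$
Let $U$ be its image and $\kappa$ the codimension of $U$ in~$W^r$. We first show
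that
\begin{equation}\label{kappa}
\kappa\geq(r-\rho)/2.
\end{equation}

Set $E=\Pi^{-1}(R^r)$. For $\nu\in E$, the identities \eqref{monomial} give
$$
\prod_{\bt\in\Sigma}c_\bt^{\nu_\bt}
=\prod_{s=1}^r\prod_{t\in I}\gamma_{s,t}^{-\Pi_s(\nu)_t}=1\quad\text{in }k^*/{k^*}^p.
$$
Hence $\nu$ is a relation among the points $P_{\bt,v}$ for every~$v$, and the
associated element of~$G_v$ is the image of
$\delta_\nu=\prod_\bt\delta_\bt^{\nu_\bt}\in L^*/{L^*}^p$. Consider the bilinear
forms
$$
\psi_v\colon E\times E\to\F_p,\qquad
(\nu,\nu')\mapsto\langle\delta_\nu,\delta_{\nu'}\rangle_v .
$$
For $v\in S_2$ we have $\psi_v=0$ by the second case of Proposition~\ref{vanish}.
For $v\notin S\cup B(f)$ all $c_\bt$ are units at~$v$, so $v(f(P_{\bt,v}))$ is
divisible by~$m$, and $\psi_v=0$ by the first case. The reciprocity law (H1) now
reads
$$
\sum_{s=1}^r\psi_{v_s}=-\sum_{v\in B(f)}\psi_v .
$$
By (H4), the right-hand side has rank at most~$\rho$.

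For the left-hand side, note that $f(P_{\bt,v_s})$ lies in
$\gamma_{s,t_s}{k_{v_s}^*}^m$. By Proposition~\ref{rigid}, applied at~$v_s$, the
image of $\delta_\nu$ in $G_{v_s}$ is $\prod_t\alpha(Q_t)^{\Pi_s(\nu)_t}$. This
means that $\psi_{v_s}$ is the pull-back under $\Pi_s$ of the nonzero form on~$R$
of Proposition~\ref{nonzero}. The orthogonal sum of these $r$ forms is a form of
rank at least~$r$ on~$R^r$. The subspace $\Pi(E)=U\cap R^r$ has codimension at
most~$\kappa$ in~$R^r$, so the restriction of the sum to it has rank at least
$r-2\kappa$. The same then holds for its pull-back $\sum_s\psi_{v_s}$ to~$E$. We
conclude that $r-2\kappa\leq\rho$, which is~\eqref{kappa}.

It remains to bound $\#\Sigma$ in terms of~$\kappa$. Let $U_s\subset W$ be the set
of $s$-th components of those elements of~$U$ whose first $s-1$ components are
zero. Then $\dim U=\sum_s\dim U_s$. Since $W$ has dimension~$4$, there are at
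least $\kappa/4$ indices $s$ with $U_s\neq W$. Suppose that two elements of
$\Sigma$ agree in their first $s-1$ coordinates and have $s$-th coordinates $t$
and~$t'$. Applying $\Pi$ to the difference of the corresponding basis vectors
of~$\F_p^\Sigma$, we see that $U_s$ contains the difference of the basis vectors
of $\F_p^I$ indexed by $t$ and~$t'$. Such differences span~$W$. So if $U_s\neq W$,
then for given $t_1,\dots,t_{s-1}$ at most four values of $t_s$ occur in~$\Sigma$.
Choosing the coordinates one after another, we find
$\#\Sigma\leq5^r(4/5)^{\kappa/4}$, and the theorem follows from~\eqref{kappa}.
\end{proof}

\begin{rem}\label{limits}
The roots of unity enter through (H1). If $k$ does not contain~$\mu_p$, then the
cup product of two Kummer classes has coefficients in $\mu_p^{\otimes2}$, which is
not isomorphic to~$\mu_p$, and it does not lie in the Brauer group. For this
reason our argument gives nothing for odd~$m$ over~$\Q$.
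\end{rem}


\section{Counting the counterexamples}\label{counting}

To apply Theorem~\ref{fewtwists} we need the twists to be locally soluble and the
set $B(f)$ to be small. It is enough to bound the number of primes whose square
divides the discriminant, so we can do without a squarefree sieve. We use the
sieve of Ekedahl~\cite{Ek} in the following form (see \cite[Section~3]{BBL} for
number fields). If $Y\subset\A^{n+1}_\OO$ is a closed subscheme of codimension at
least~$2$, then the set of $f\in V(\OO)$ that reduce to a point of~$Y$ at some
place $v$ with $q_v>q$ has upper density tending to zero as $q\to\infty$.

Let $S$ be a finite set of places containing the infinite ones. We call
$f\in V(\OO)$ {\em good outside~$S$} if
\begin{itemize}
\item[(i)] $f$ is regular,
\item[(ii)] for each $v\notin S$, the reduction of $f$ is nonzero and has a simple
root in $\P^1(\overline{\F}_v)$, and
\item[(iii)] there are at most $5dn$ places $v\notin S$ with $v(\Delta(f))\geq2$.
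\end{itemize}

\begin{proposition}\label{sieve}
For every $\theta>0$ there is a finite set $S_0$ of places, containing the
infinite places and the places dividing~$m$, such that the following hold for
every finite set $S\supset S_0$.
\begin{enumerate}
\item If $f$ is good outside $S$, then $C_{cf}(k_v)$ is nonempty for all
$v\notin S$ and all $c\in\OO_v^*$.
\item Let $\FF_0\subset V(\OO)$ be a residue class modulo a nonzero ideal $\fa$
whose prime factors lie in~$S$, and let $\sigma$ be its density. Then the forms in
$\FF_0$ that are not good outside $S$ have upper density at most $\theta\sigma$.
\end{enumerate}
\end{proposition}
\begin{proof}
For the first statement we may assume, after interchanging $x$ and $z$ if
necessary, that the reduction of $f(x,1)$ has a simple root. By Eisenstein's
criterion, the reduction of $y^m-cf(x,1)$ is then absolutely irreducible. By the
Weil bound it has $q_v+O(q_v^{1/2})$ zeros in $\F_v^2$, where the implied constant
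depends only on $m$ and~$n$. At most $n$ of them have $y=0$, and the others lift
to~$\OO_v$ because $v \nmid m$. So the statement holds as soon as $S_0$ contains
all places with $q_v$ below a suitable bound.

For the second statement, let $Y\subset\A^{n+1}_\OO$ be the closed subscheme of
forms that are zero or have no simple root. A nonzero form in~$Y$ has at most
$n/2$ distinct roots, so $Y$ has codimension at least~$2$ in every fiber. As
$\Delta$ is absolutely irreducible in characteristic zero, the singular locus of
$\Delta=0$ has codimension at least~$2$ in $\A^{n+1}$ over all but finitely
many~$\F_v$. Moreover, among the lifts modulo $\fp_v^2$ of a smooth $\F_v$-point
of $\Delta=0$, a fraction $1/q_v$ satisfies $v(\Delta)\geq2$. Hence there is a
constant $A$ such that, for every finite~$v$, each of the two conditions
$$
f\bmod\fp_v\in Y(\F_v)\qquad\text{and}\qquad v(\Delta(f))\geq2
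$$
holds for a fraction at most $Aq_v^{-2}$ of the classes modulo~$\fp_v^2$. We
enlarge $S_0$ so that $\sum_{v\notin S_0}Aq_v^{-2}\leq\theta/2$.

The forms that fail (i) have density zero. For any fixed~$q$, the Chinese
Remainder Theorem shows that the forms in $\FF_0$ that fail (ii) at a place with
$q_v\leq q$ have density at most $\theta\sigma/2$. Letting $q$ tend to infinity
and applying Ekedahl's sieve, we find that those failing (ii) have upper density
at most $\theta\sigma/2$.

Finally, if $f$ is regular and $H(f)\leq X$, then the norm of $\Delta(f)$ is a
nonzero integer of size $O(X^{d(2n-2)})$. So for large~$X$ there are at most $5dn$
places with $q_v>X^{1/5}$ and $v(\Delta(f))\geq2$. If $f$ fails~(iii), then we
must therefore have $v(\Delta(f))\geq2$ for some $v\notin S$ with
$q_v\leq X^{1/5}$. For these places and large $X$ we have
$|\fa\fp_v^2|\leq X^{1/2}$, so by~\eqref{count} the number of such $f$ in~$\FF_0$
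is at most
$$
(1+o(1))\,\sigma Z(X)\sum_{v\notin S}Aq_v^{-2}\leq(1+o(1))\,\frac{\theta\sigma}{2}\,Z(X).
$$
This proves the second statement.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
The first statement follows from the second with $\varepsilon=1/2$, so we prove
the second. Choose $\theta$ with $0<\theta<2^{-d}$ and
\begin{equation}\label{theta}
2^{D+1}\theta\leq\varepsilon\,(2^{-d}-\theta).
\end{equation}
Take $S_0$ as in Proposition~\ref{sieve}, set $\rho_0=(d+2)n(\#S_0+5dn)$, and
choose $r$ so large that $(4/5)^{(r-\rho_0)/8}\leq\theta$. With this $S_0$ and
this~$r$, let $S=S_0\cup S_1\cup S_2$ and the constants $c_\bt$ be as in
Section~\ref{twists}. By the Chinese Remainder Theorem there is a residue class
$\FF_0\subset V(\OO)$, modulo an ideal whose prime factors lie in~$S$, such that
every $f\in\FF_0$ has the following properties: $f(1,0)$ is a nonzero $m$-th power
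at each finite place of~$S_0$, the form $f$ is special at each place of~$S_1$, and
it satisfies condition~(2) of Proposition~\ref{vanish} at each place of~$S_2$. Let
$\sigma>0$ be the density of~$\FF_0$.

Suppose that $f\in\FF_0$ is good outside~$S$. Then $f$ is adapted and
$\#B(f)\leq\#S_0+5dn$. By Proposition~\ref{brauer} and Theorem~\ref{fewtwists},
\begin{equation}\label{few}
\#\{\bt\in I^r : C_{c_\bt f}(\Ad)^{\Br}\neq\emptyset\}\leq5^r\theta .
\end{equation}
If in addition $f(1,0)$ is positive at all real places, then all $5^r$ curves
$C_{c_\bt f}$ are locally soluble. Indeed, at a place of~$S_0$ there is a point
above $(1:0)$. At $v_s$ there is a point above $Q_{t_s}$, by
Proposition~\ref{rigid}. At a place of~$S_2$ the form $f$ has a root, which gives
a point with $y=0$. The remaining places are covered by Proposition~\ref{sieve}.
The sign condition holds for a fraction at least $2^{-d}$ of~$\FF_0$, so the forms
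in $\FF_0$ that satisfy it and are good outside~$S$ have lower density at least
$(2^{-d}-\theta)\sigma$.

We now rescale the constants $c_\bt$ so that they become integral and of about the
same size. By weak approximation, there are $h_\bt\in k^*$ such that all complex
embeddings of $c_\bt h_\bt^m$ have absolute value between $1$ and~$2$. Let $K$ be
the $m$-th power of a positive integer such that $c'_\bt=Kc_\bt h_\bt^m$ lies
in~$\OO$ for all~$\bt$. Then $C_{c'_\bt f}$ is isomorphic to $C_{c_\bt f}$, and
\begin{equation}\label{heights}
K\,H(f)\leq H(c'_\bt f)\leq2K\,H(f).
\end{equation}
We set
$$
\FF=\bigcup_{\bt\in I^r}c'_\bt\,\FF_0,
$$
which is a finite union of residue classes. The union is disjoint: for
$f\in\FF_0$, the coefficient of $x^n$ in $c'_\bt f$ equals
$\eta_s\pi_s\gamma_{s,t_s}^{-1}$ up to an $m$-th power in $k_{v_s}$, and this
determines~$t_s$.

By the upper bound in~\eqref{heights}, the forms in $\FF$ that define a locally
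soluble curve have lower density
$$
\ell\geq5^r\,(2^{-d}-\theta)\,\sigma\,(2K)^{-D}>0.
$$
On the other hand, a form in $\FF$ of height at most~$X$ is equal to $c'_\bt f$
for some $f\in\FF_0$ with $H(f)\leq X/K$. We bound the number of $\bt$ that give a
nonempty Brauer--Manin set by~\eqref{few} if $f$ is good outside~$S$, and by $5^r$
if it is not. By Proposition~\ref{sieve} and~\eqref{theta}, the forms in $\FF$
whose curve has a nonempty Brauer--Manin set therefore have upper density at most
\[
(5^r\theta\cdot\sigma+5^r\cdot\theta\sigma)\,K^{-D}
=5^r\cdot2^{D+1}\theta\,\sigma\,(2K)^{-D}\leq\varepsilon\ell. \qedhere
\]
\end{proof}


\end{document}
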